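# Monotone Lagrangian tori must intersect: an obstruction from the quantum connection

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that any two monotone Lagrangian tori in $\mathbb{CP}^n$ intersect. In particular, every such torus is non-displaceable. More generally, any two integral aspherical Lagrangians intersect in a toric Fano manifold, a flag variety, a Fano complete intersection, a Fano manifold of complex dimension at most three, or a product of these. The case of $S^2\times S^2$ answers a question of Hind and Kerman. No non-vanishing of Lagrangian Floer cohomology is assumed. We show instead that a disjoint pair forces a particular kind of reducibility of the quantum connection.

## 1. Introduction

Throughout, $(X^{2n},\omega)$ is a closed, simply connected symplectic manifold with $[\omega]=c_1(X)$. Lagrangians are closed and connected. A Lagrangian $L$ is *monotone* if the Maslov index equals $2\omega$ on $\pi_2(X,L)$. It is *integral* if $\omega(\pi_2(X,L))\subset\mathbb Z$, and *aspherical* if its universal cover is contractible. Orientable monotone Lagrangians are integral.

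Non-displaceability is usually proved by showing that $HF^*(L,L)\ne0$. As Smith [Sm] emphasises, there is no general procedure for deciding whether this holds. He treats symmetric Lagrangians, in part by pushing relations in quantum cohomology through the closed–open map. We drop symmetry and use the quantum differential equation in place of the ring relations.

### Previous results

The monotone toric fibre is non-displaceable [CO, EP], and so are many exotic tori whose disc potentials can be computed. It is not known whether every monotone torus has non-zero Floer cohomology for some local system [HK, F]. For arbitrary tori, the best results I know concern intersections with one standard torus.

* Hind and Kerman [HK] proved that every integral torus in $S^2\times S^2$ meets the product of equators. They asked whether every pair of monotone tori there intersects [HK, Question 1.4].
* Boustany proved the analogous result for the Clifford torus in del Pezzo surfaces obtained by one to five blow-ups. Faisal and Li proved it for monotone tori in $\mathbb{CP}^n$. See [F, §§1–2] for both.
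* Faisal [F, Theorem 1] proved that every integral aspherical spin Lagrangian in a monotone toric manifold meets the monotone toric fibre.

### New results

**Theorem A.** *Let $X$ be a product of one or more manifolds of the following types, with a Kähler form in the class $c_1$:*

* *toric Fano manifolds;*
* *flag varieties $G/P$;*
* *Fano complete intersections in projective space;*
* *Fano manifolds of complex dimension at most $3$.*

*Then any two integral aspherical Lagrangians in $X$ intersect.*

**Corollary.** *Let $X$ be as in Theorem A.*

1. *Any two monotone Lagrangian tori in $X$ intersect. No symplectomorphism displaces a monotone torus.*
2. *For any real structure on $X$, at most one component of the real locus is orientable and aspherical.*

For (2), average the Kähler form to make the involution antisymplectic. Doubling discs then shows that each real component is monotone.

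Asphericity cannot be dropped. There are displaceable orientable monotone Lagrangians in projective spaces [OU], and $\mathbb{RP}^n$ is disjoint from a monotone torus for $n>1$ [KS, Proposition 3.2.1].

Theorem A follows from an obstruction valid for every $X$. Let $\mathbb K=\mathbb C(q)$. The *quantum connection* is the differential module
$$M=H^*(X;\mathbb C)\otimes\mathbb K,\qquad \nabla=q\partial_q+c_1\star ,$$
where spheres of Chern number $d$ are weighted by $q^d$. A *submodule* is a $\nabla$-invariant $\mathbb K$-subspace. The residue at $q=0$ is $N=c_1\cup$. Since $c_1^n\neq0$, the monodromy around $0$ has exactly one Jordan block of size $n+1$. Call a subquotient of $M$, or of its dual, *maximal* if its monodromy has a block of this size. Consider the condition

> **(M)** Some irreducible subquotient of $M$ is maximal.

It holds whenever $M$ is semisimple.

**Theorem B.** *If $X$ contains two disjoint integral aspherical Lagrangians, then $M$ has a submodule $K$ such that neither $K$ nor $M/K$ is maximal. In particular, (M) fails.*

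Section 5 verifies (M) for the manifolds in Theorem A, and for every Fano manifold with a positive Laurent polynomial mirror. I do not prove (M) for all Fano manifolds. Nor do I prove that the tori have non-zero Floer cohomology.

**Idea of the proof.** Take a Hamiltonian that is small on $L$ and large away from $L$. Divide its filtered $S^1$-equivariant Floer complex by the subcomplex generated in negative degrees. Integrality makes $\nabla$ divisible by $q$ after continuation. The operator $\nabla/q$ has degree zero, so it respects this quotient. Together with asphericity, this shows that the part of $M$ lost in the quotient is not maximal. For two disjoint Lagrangians, a degree count shows that the two lost parts account for all of $M$.

The motivation is Tonkonog's theorem that the disc potential of a monotone torus determines the quantum period [T]. We do not use that theorem.

## 2. The filtered equivariant Floer complex

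Coefficients are complex. Put $A=\mathbb C[q,u]$ with $|q|=|u|=2$, and regard $\mathbb K$ as an $A$-algebra by setting $u=1$. On $H^*(X)\otimes A$ the quantum connection is $uq\partial_q+c_1\star$.

Define $X_H$ by $\omega(X_H,\cdot)=dH$. For a non-degenerate Hamiltonian, a *generator* is a symbol $q^j(x,w)$, where $j\in\mathbb Z$, $x$ is a one-periodic orbit and $w$ is a capping disc. We identify $(x,w\#\beta)$ with $q^{c_1(\beta)}(x,w)$. The action is
$$\mathcal A=j+\int w^*\omega+\int H(t,x(t))\,dt .$$
The degree is normalised to be the Morse index for a small Morse function.

Solutions of $\partial_sv+J(\partial_tv-X_H)=0$ run from an input $x$ at $s=-\infty$ to an output $y$ at $s=+\infty$. Their energy $E(v)=\int|\partial_sv|^2$ satisfies
$$\mathcal A(y)-\mathcal A(x)=E(v)+\int(\partial_sH)(v).$$

We always start with an autonomous $H$ whose action spectrum does not contain $0$. We then make a small non-degenerate perturbation $\tilde H$, supported near the periodic orbits. Generators and actions refer to $\tilde H$.

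Fix a closed cooriented submanifold $D$ of codimension two, Poincaré dual to $c_1$. Generically it misses the orbits of $\tilde H$. The *weight* of a generator is
$$m\big(q^j(x,w)\big)=j+w\cdot D .$$
We also write $m$ for the operator that multiplies each generator by its weight.

**Proposition 2.1.** *Fix $\eta>0$, finitely many such Hamiltonians, and monotone homotopies $H_s$ between them. For sufficiently small perturbations the following hold.*

**(a)** *The $\mathbb C[u]$-span $C(H)$ of the generators of positive action is a finite free graded $A$-module with an $A$-linear differential $\delta$. It carries a chain map of degree $2$,*
$$\nabla=u\,m+\iota ,$$
*where $\iota$ is $A$-linear and counts only solutions meeting $D$.*

**(b)** *There are $A$-linear continuation maps $c:C(H)\to C(H')$ for $H\le H'$, and PSS maps $P:H^*(X)\otimes A\to C(H)$ for $H>0$. Up to homotopy they are compatible with each other and with the connections. They induce isomorphisms on cohomology after tensoring with $\mathbb K$.*

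**(c)** *Every cylinder counted in these operations satisfies*
$$\mathcal A(y)-\mathcal A(x)\ \ge\ E(v)+\int(\partial_sH_s)(v)-\eta , \tag{1}$$
*where $H_s$ is the unperturbed homotopy. For $\delta$ and $\iota$ this homotopy is constant.*

This is a filtered form of Seidel's connection [Se]; see also [LJ]. We recall the construction in a model that makes the energy visible. Transversality, compactness and gluing are the usual ones for monotone manifolds.

*Proof.* **The complex.** Consider step functions $\tau:\mathbb R\to\mathbb R/\mathbb Z$ with jumps $\theta_1,\dots,\theta_k\in[0,1]$ at points $s_1\le\dots\le s_k$. Attach Floer data to $\tau$ which, at distance more than $1$ from the jumps, are the non-equivariant data rotated by $\tau(s)$. For the Hamiltonian take
$$\int\chi(s-s')\,\tilde H_{s,\,t-\tau(s')}\,ds', \tag{2}$$
where $\chi\ge0$ is a bump function on $[-1,1]$ of integral one.

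Choose the almost complex structures generically, by induction on $k$, close to given reference structures. They should depend only on the function $\tau$ and be compatible with gluing. They should also be equivariant under rotation, and under translation when $H_s$ is constant. Count rigid pairs $(\tau,v)$ modulo these symmetries, with weight $u^k$.

In one-dimensional moduli spaces the faces $\theta_j=0$ and $\theta_j=1$ cancel. On a face $s_j=s_{j+1}$ the data depend on the two angles only through their sum, so this face is empty for dimension reasons. The remaining boundary consists of broken solutions. This defines $\delta$, the continuation maps and their homotopies.

For $P$, add the point $s=-\infty$ to the cylinder and constrain its image to a cycle. Use the constant Hamiltonian $\min H$ and a fixed $J$ on $s\le0$. Place the jumps in $s\ge-1$, with data depending only on $\tau|_{s>-1}$. The face $s_1=-1$ is again empty for dimension reasons.

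**The connection.** Complete the graph of $\tau$ to a staircase on the cylinder by inserting arcs of lengths $\theta_j$. The operator $\iota$ counts solutions with a marked point on the staircase that maps to $D$.

The faces $\theta_j=0$ and $\theta_j=1$ now cancel except when the marked point lies on the full circle $s=s_j$. What remains counts solutions with $k-1$ jumps and an arbitrary point mapped to $D$. Each such solution contributes $v\cdot D=m(y)-m(x)$. Orient the pairs $(s_j,\theta_j)$ so that this relation reads
$$[\delta,\iota]+u[\delta,m]=0 .$$
Then $\nabla$ is a chain map. The same argument shows that continuation maps commute with $\nabla$ up to homotopy.

For $P$ there are two more contributions. On the face $s_1=-1$, the initial ray of the staircase sweeps out the disc $\{s\le-1\}$, which completes the count of $v\cdot D$. The marked point can also reach $s=-\infty$, which gives $P(c_1\star\,\cdot\,)$, as in the usual proof that PSS is a module map. Hence $P$ intertwines the connections.

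**The filtration.** By (2), the perturbation changes the energy identity by at most $(k+1)\eta'$, where $\eta'$ tends to $0$ with the perturbation. The quantity $\mathcal A(x)-|x|/2$ is independent of the capping, and it is bounded uniformly over small perturbations. An operation with $k$ jumps has degree $-2k+O(1)$, so it changes the action by $-k+O(1)$. For $\eta'\le\frac12$ this bounds $k$ in terms of the unperturbed Hamiltonians.

Thus all operations are polynomial in $u$, and (1) holds for small perturbations. The action spectra have a gap around $0$, so positive action is preserved.

Finally, the cones of $c$ and $P$ are finite free graded complexes. They are acyclic at $(q,u)=(1,0)$ by ordinary Floer theory. Hence they are acyclic on a non-empty Zariski open set invariant under scaling, and therefore over $\mathbb K$. ∎

**Duality.** For $H>0$ put
$$C^\vee(H)=\operatorname{Hom}_A\big(C(-H),\,qA\big).$$
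This is spanned by the duals $x^\vee$ of the generators of $-H$ with negative action. Reversing the orbit identifies $x^\vee$ with a generator of $H$ of action $-\mathcal A(x)$, weight $-m(x)$ and degree $2n-|x|$. We use this grading.

The substitution $(s,t)\mapsto(-s,-t)$ turns the moduli spaces for $-H$ into moduli spaces of the above kind for $H$. So Proposition 2.1 and all of Section 3 apply equally to $C^\vee(H)$. One uses the transposed maps, including the transpose of the reversed PSS map, and replaces $M$ by its dual $M^\vee$. Under Poincaré duality, $M^\vee$ has connection $q\partial_q-c_1\star$.

**Truncation.** For either kind of complex $C$, let $Z\subset C$ be the smallest $A$-subcomplex containing all elements of negative degree. Put
$$\bar C=C/Z .$$
This complex vanishes in negative degrees.

## 3. One Lagrangian

Let $L$ be integral and aspherical. Choose a generic metric on $L$, so that the closed geodesics have only finitely many lengths below any bound. After scaling the metric, $L$ has a closed Weinstein neighbourhood $U=\{r\le4\}$, where $r$ is the norm on $T^*L$. Let $\lambda$ be the Liouville form on $U$.

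Since $X$ is simply connected, $H_2(X,L;\mathbb Z)$ is generated by discs. So $(\omega,\lambda)$ defines an integral class in $H^2(X,U)$. Choose $D\subset X\setminus U$ dual to it. For generators whose orbit lies in $U$,
$$\mathcal A(x)=m(x)+a(x),\qquad m(x)\in\mathbb Z,\qquad a(x)=\int x^*\lambda+\int H\,dt. \tag{3}$$
For $H=h(r)$, the non-constant orbits occur where $h'(r)$ is the length of a closed geodesic, and $a=h(r)-rh'(r)$.

**Proposition 3.1.** *There is a Hamiltonian $H>0$, with $H>n+3$ outside $U$, such that for all sufficiently small perturbations the kernel of*
$$P:M\longrightarrow H^*\big(\bar C(H)\otimes_A\mathbb K\big)$$
*is contained in a non-maximal submodule of $M$.*

### 3.1. A crossing estimate

Fix $\ell_0>0$ smaller than the length of every closed geodesic. On the shell $\{1\le r\le3\}$, all Hamiltonians used on cylinders will equal $\ell_0r$ up to an additive function of $s$. The almost complex structures there will be close to a fixed one of contact type. The next estimate is of a kind due to Usher [U] and Hein [He].

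**Lemma 3.2.** *There is $\hbar\in(0,1)$, depending only on the data on the shell, such that every solution on the cylinder that meets $\{r=2\}$ has energy at least $\hbar$.*

*Proof.* Trajectories of $X_H$ in the shell preserve $r$, and their endpoints after time one are a definite distance apart. By Gronwall's inequality there is $b>0$ such that every loop $x$ meeting $\{|r-2|\le\frac12\}$ satisfies $\int|\dot x-X_H|^2\ge b$. Hence the set $\Omega=v^{-1}\{|r-2|\le\frac12\}$ has area at most $E(v)/b$.

The graph of $v$ is holomorphic for an almost complex structure on $(\mathbb R\times S^1)\times X$ that has uniformly bounded geometry over the shell. Apply the monotonicity lemma at a point where $r(v)=2$. It bounds the area of the graph over $\Omega$ below by a uniform positive constant. That area is at most a uniform constant times $\operatorname{area}(\Omega)+E(v)$, and the lemma follows. ∎

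### 3.2. The Hamiltonians

Fix $0<\epsilon<\hbar/10$. For $i\ge1$ choose smooth functions $H_i=h_i(r)$, constant outside $U$, as follows.

* On $[0,\rho_i]$, the slope $h_i'$ increases strictly from $0$ to a number $\ell_i>1$ that is not a geodesic length. Here $\rho_i\ell_i<\epsilon$.
* The slope equals $\ell_i$ on $[\rho_i,\frac12]$ and decreases strictly to $\ell_0$ on $[\frac12,1]$.
* On $[1,4]$ the slope is independent of $i$. It equals $\ell_0$ on $[1,3]$ and then decreases to $0$.
* We have $h_i'\le h_{i+1}'$, and the values $h_i(0)\in(2\epsilon,3\epsilon)$ increase strictly. They are chosen so that $0$ is not in any action spectrum.
* The slopes $\ell_i$ grow so fast that $h_1(1)>n+3$ and
$$h_{i+1}(\tfrac12)>\max H_i+2\ell_i+5. \tag{4}$$

Choose decreasing radii $r_i\in(0,\rho_{i+1})$ with $h_{i+1}'(r_i)\le1$. For $H_i$, and for the continuation from $H_i$ to $H_{i+1}$, take reference almost complex structures of contact type on $\{r_i\le r\le3\}$.

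Write $C_i=C(H_i)$, and define $c:C_i\to C_{i+1}$ using the linear homotopy. Each $H_i$ enters only finitely many of the geometric constructions below. We may therefore take its perturbation small enough for all of them. In particular, the error $\eta$ in (1) is less than $\epsilon$, and for $c$ it is also less than $h_{i+1}(0)-h_i(0)$.

Call a generator *inner* if it comes from an orbit in $\{r\le\rho_i\}$, and *outer* otherwise. Inner generators satisfy
$$\epsilon<a(x)<3\epsilon. \tag{5}$$

**Lemma 3.3.** *No component of $c$ lowers the action. Every component with an outer output raises it by at least $\hbar/2$.*

*Proof.* The first claim follows from (1). Let $v$ be a solution from $x$ to an outer generator $y$. If $v$ meets $\{r=2\}$, use Lemma 3.2. If $v$ lies outside $\{r\le2\}$, then $\int\partial_sH_s>1$ by (4).

Suppose that $v$ lies in $\{r<2\}$. We bound the length of $y$ by using a second symplectic form. Choose $\phi:[0,2]\to[0,1+1/\ell_{i+1}]$ with $\phi'>0$ and $\phi(r)=r/r_i$ on $[0,r_i]$. Require also that $\phi/r$ be locally constant near the finitely many radii carrying orbits of $H_i$ or $H_{i+1}$. We take the Hamiltonian perturbations in $\{r\le 2\}$ to be supported where $\phi/r$ is locally constant.

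The exact symplectic form $d(\phi(r)\lambda/r)$ tames our almost complex structures. With respect to it, the vector field of $h(r)$ is Hamiltonian, generated by
$$h^\phi(r)=\int_0^r\phi'h' .$$
The perturbations are also Hamiltonian for this form. The homotopy $h_s^\phi$ is monotone, because $h_i'\le h'_{i+1}$. So the new action $h^\phi-\phi h'$ increases from $x$ to $y$, up to an arbitrarily small error.

We have $0\le h_i^\phi\le h_{i+1}^\phi\le2$. The new action of $x$ is therefore at least $-2\ell_i$. That of $y$ is at most $2-\ell$, where $\ell$ is the slope at $y$. Hence $\ell\le2\ell_i+3$.

Since $v$ misses $D$, we have $m(x)=m(y)$. Up to a small error, (3) gives
$$\mathcal A(y)-\mathcal A(x)\ \ge\ h_{i+1}(\tfrac12)-\ell-\max H_i ,$$
and the right side exceeds $2$ by (4). ∎

### 3.3. Dividing the connection by $q$

Fix an integer $k\ge2/\hbar$.

**Lemma 3.4.** *The map $c^k\circ\nabla\circ c:C_i\to C_{i+k+1}$ is divisible by $q$.*

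*Proof.* Call a generator *high* if its action exceeds $4\epsilon$. By (3) and (5), a high inner generator has weight at least $1$, and so has action greater than $1$. This is where integrality is used.

The map $c^k$ sends high generators into $qC$. To see this, follow a sequence of $k$ components of $c$. If it passes through an inner generator, the action exceeds $1$ from then on. Otherwise Lemma 3.3 shows that the action rises by at least $k\hbar/2\ge1$.

It remains to show that $\nabla c(x)$ involves only high generators. By Lemma 3.3, $c(x)$ involves only generators of action at least $\hbar/2>5\epsilon$ and inner generators of weight zero.

On the first kind, $\nabla$ lowers the action by less than $\epsilon$. On the second kind, $\nabla=\iota$. A solution counted by $\iota$ must then cross $\{r=2\}$ to reach $D$, so its output has action at least $\hbar-\eta$. In both cases the outputs are high. ∎

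Define
$$\partial=q^{-1}c^k\nabla c:\ C_i\longrightarrow C_{i+k+1}.$$
This is a $u$-linear chain map of **degree zero**. For $f\in A$ it satisfies
$$\partial(fz)=f\,\partial z+u\,(\partial_qf)\,c^{k+1}z. \tag{6}$$
It follows that $\partial$, like $c$, preserves the subcomplexes $Z_i\subset C_i$ generated in negative degrees.

### 3.4. A closed–open functional

Let $\mathrm{ev}:H^*(X)\to\mathbb C$ be restriction to a point. Its kernel is $H^{>0}(X)=\ker N^n$.

**Lemma 3.5.** *For each $i$ there is an $A$-linear map $\mathrm{co}:C_i\to A/(q)$ of degree zero such that $\mathrm{co}\circ\delta=0$ and $\mathrm{co}(P\alpha)=\mathrm{ev}(\alpha)$ for all $\alpha\in H^*(X)$. In particular, $\mathrm{co}(Z_i)=0$.*

*Proof.* **A centre for contractible loops.** Let $\Gamma=\pi_1(L)$, and let $\Sigma$ be the simplex of finitely supported probability measures on $\Gamma$. The group $\Gamma$ is torsion-free, so it acts freely on the set of faces of $\Sigma$. Since the universal cover $\tilde L$ is contractible, there is an equivariant map $\Sigma\to\tilde L$ that is smooth on every face.

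Choose a compactly supported smooth function $\psi\ge0$ on $\tilde L$ whose translates sum to $1$. A loop $\gamma$ in $\tilde L$ defines the measure $g\mapsto\int\psi(g^{-1}\gamma(t))\,dt$, and hence a point of $\tilde L$. This descends to a smooth map $\zeta$ from the contractible loops in $L$ to $L$. It is invariant under rotation of loops. On constant loops it is homotopic to the identity.

**The functional.** Fix a generic point $p\in L$. For a generator $q^j(x,w)$, count solutions $v:(-\infty,0]\times S^1\to X$ for $H_i$, with input $x$, such that:

* $v(0,\cdot)$ is a contractible loop in $L$;
* $\zeta(v(0,\cdot))=p$;
* $j+\omega(w\#v)=0$.

Use step functions with jumps in $s\le1$, with data depending only on $\tau|_{s<1}$, and weight each jump by $u$. Such half-cylinders are familiar from the comparison of Floer theory with loop space homology [CL].

Fix a lift of $p$. It singles out a lift of the boundary loop to $\tilde L$, so a trivialisation of $T\tilde L$ orients the moduli spaces. Since the boundary is contractible in $L$, the Maslov index of $w\#v$ is twice its area. Hence $\mathrm{co}$ has degree zero.

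The energy is at most $3\epsilon+\eta$ minus the action of the generator. So $\mathrm{co}$ vanishes on $qC_i$. There is also no bubbling, because non-constant holomorphic discs and spheres have area at least $1$.

Since $\zeta$ is rotation invariant, the angle of a jump at $s=1$ is irrelevant. That face is therefore empty in one-dimensional moduli spaces. The only remaining boundary is breaking at the input, so $\mathrm{co}\circ\delta=0$.

By gluing, $\mathrm{co}(P\alpha)$ counts perturbed discs of area zero with the above boundary constraints and with centre on a cycle dual to $\alpha$. Scale the Hamiltonian down to the constant $\min H_i$. The energy remains below $1$, so the count is unchanged. At the end all solutions are constant maps to the finite set $(\zeta|_L)^{-1}(p)$. A generic cycle of positive codimension misses this set. For $\alpha=1$ the signed count is $\pm1$, and we normalise it to be $1$. ∎

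### 3.5. Proof of Proposition 3.1

Let $K_i$ be the kernel of $M\to H^*(\bar C_i\otimes_A\mathbb K)$. These subspaces increase with $i$. Put $K=\bigcup_iK_i$. We show that $K$ is a non-maximal submodule, which proves the proposition with $H=H_1$.

Set $u=1$ and write $Y_i=Z_i+\delta C_i$. A polynomial vector $\alpha\in H^*(X)[q]$ lies in $K$ exactly when $f(q)P\alpha\in Y_i$ for some $i$ and some polynomial $f\ne0$. The maps $c$ and $\partial$ preserve the subspaces $Y_i$, and $\mathrm{co}$ kills them.

If $P\alpha\in Y_i$, then $q\,\partial P\alpha\in Y_{i+k+1}$. This cycle is cohomologous to $P\nabla\alpha$. Such vectors $\alpha$ span $K$, so $K$ is a submodule.

Now let $\alpha\in K\cap H^*(X)[q]$. Choose $f=q^df_0$ with $f_0(0)\ne0$ and $fP\alpha\in Y_i$. Applying (6) $d$ times gives
$$\partial^d(fP\alpha)\equiv d!\,f_0(0)\,c^{d(k+1)}P\alpha \pmod q .$$
The left side is killed by $\mathrm{co}$. By Lemma 3.5, $\mathrm{ev}(\alpha(0))=0$.

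Thus the fibre at $q=0$ of the saturated lattice $K\cap H^*(X)[q]$ lies in $\ker N^n$. The residue on this lattice is the restriction of $N$. It is nilpotent, so the monodromy of $K$ is conjugate to the restriction of $e^{-2\pi iN}$. Hence $K$ is not maximal. ∎

## 4. Two Lagrangians: proof of Theorem B

Let $L$ and $L'$ be disjoint, and choose disjoint neighbourhoods $U$ and $U'$. The group $H_2(X,L\sqcup L';\mathbb Z)$ is generated by discs on $L$ and discs on $L'$. So a single $D$, disjoint from $U\cup U'$, serves for both.

Apply Proposition 3.1 to $L$, and its dual version to $L'$. We obtain Hamiltonians $H,H'$ and non-maximal submodules $K\subset M$ and $K'\subset M^\vee$. They contain the kernels of
$$M\to H^*\big(\bar C(H)\otimes\mathbb K\big),\qquad M^\vee\to H^*\big(\bar C^\vee(H')\otimes\mathbb K\big).$$

Since $U\cap U'=\emptyset$, we have $H+H'>n+3$ everywhere. By (1), the continuation map $c:C(-H')\to C(H)$ for the linear homotopy raises the action by more than $n+2$. It is therefore divisible by $q^{n+2}$. Hence
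$$\Delta=q^{-n-1}c\ \in\ \operatorname{Hom}_A\big(C(-H'),qC(H)\big)=C^\vee(H')\otimes_AC(H)$$
is a cycle of degree $2n-2(n+1)=-2$. Its image in $\bar C^\vee(H')\otimes_A\bar C(H)$ is zero, because that complex vanishes in negative degrees.

Now tensor with $\mathbb K$. By Proposition 2.1(b) and its dual, the class of $\Delta$ is $q^{-n-1}\Psi\in M^\vee\otimes M$, where $\Psi$ is an automorphism of the differential module $M$. The Künneth formula over the field $\mathbb K$ gives
$$\Psi\in K'\otimes M+M^\vee\otimes K .$$
Thus $\Psi$ maps the annihilator $K'^\perp$ into $K$. So $M/K$ is a quotient of $M/K'^\perp\cong(K')^\vee$, which is not maximal.

Neither $K$ nor $M/K$ is maximal. Every irreducible subquotient of $M$ is a subquotient of one of them, so (M) fails. ∎

## 5. Verifying condition (M)

Since $N$ is nilpotent, there is a unique entire matrix function $S(q)=1+O(q)$ with $\nabla\circ S=S\circ(q\partial_q+N)$. The local flat sections of $M$ are $Sq^{-N}\alpha$ for $\alpha\in H^*(X)$. Put
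$$\sigma=S(\mathrm{pt}),\qquad \Phi=\mathrm{ev}\circ S^{-1},\qquad R=\{\alpha\in M:\Phi(\alpha)\equiv0\}.$$
Then $\sigma$ is a flat section, $\Phi$ is a flat functional, and $R$ is a submodule. By Givental's formula for the fundamental solution [G], $\Phi(1)$ is the quantum period
$$G_X(q)=1+\sum_{d\ge2}\langle\psi^{d-2}\mathrm{pt}\rangle_{0,1,d}\,q^d .$$

The operator $N^n$ has kernel $\ker(\mathrm{ev})$ and image $\mathbb C\cdot\mathrm{pt}$. So a submodule is maximal exactly when it is not contained in $R$, and in that case $\sigma$ is one of its flat sections.

**Lemma 5.1.** *If $\sigma$ is not a section of $R$, then (M) holds.*

*Proof.* Let $V$ be the smallest submodule having $\sigma$ as a section. Then $V\not\subset R$, so $V$ is maximal. A proper submodule of $V$ does not have $\sigma$ as a section, so it lies in $R$. Hence $V/(V\cap R)$ is irreducible. It is maximal because $\sigma$ survives in it. ∎

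### 5.1. Laurent polynomial mirrors

A *positive mirror* of $X$ is a real Laurent polynomial $W$ in $n$ variables with the following properties. Its non-constant coefficients are non-negative, its Newton polytope contains $0$ in its interior, and
$$G_X(q)=\sum_{d\ge0}\frac{q^d}{d!}\,(\text{constant term of }W^d).$$

**Proposition 5.2.** *If $X$ has a positive mirror, then (M) holds.*

*Proof.* The function $f(y)=W(e^{y_1},\dots,e^{y_n})$ on $\mathbb R^n$ is proper and has positive definite Hessian. Its only critical point is a minimum $y_0$, with value $T$. We compare
$$G_X(q)=(2\pi)^{-n}\int_{(\mathbb R/2\pi\mathbb Z)^n}e^{qf(y_0+i\theta)}\,d\theta,\qquad I(q)=\int_{\mathbb R^n}e^{qf(y)}\,dy\quad(q<0).$$

*Claim: every operator $\Theta\in\mathbb C[q]\langle\partial_q\rangle$ that annihilates $G_X$ also annihilates $I$.*

By positivity, $\operatorname{Re}f(y_0+i\theta)\le T$. Equality holds at finitely many $\theta$, and for these $i\theta$ is a period of $f$. The saddle point method at $y_0$ gives
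$$G_X\sim\kappa\,e^{qT}q^{-n/2}F(1/q)\quad(q\to+\infty),\qquad I\sim\kappa'e^{qT}|q|^{-n/2}F(1/q)\quad(q\to-\infty),$$
with $\kappa,\kappa'>0$ and the same formal series $F$. Both expansions can be differentiated termwise. Hence $e^{-qT}\Theta I$ decays faster than any power of $|q|$.

For large $d$ we can write
$$q^{-d}\Theta I=\sum_{j\ge1}(-q)^{-j}\int p_j(f)\,e^{qf}\,dy$$
with finitely many polynomials $p_j$. This equals $\int_T^\infty e^{qs}g(s)\,ds$, where
$$g(s)=\sum_j\frac1{(j-1)!}\int_{\{f\le s\}}(s-f)^{j-1}p_j(f)\,dy .$$
The function $g$ is real analytic on $(T,\infty)$, since $f$ is a proper analytic submersion over this interval. By the analytic Morse lemma, near $T$ it is $(s-T)^{n/2}$ times a convergent power series. Watson's lemma and the rapid decay force this series to vanish. So $g\equiv0$, which proves the claim.

By the claim, $1\mapsto I$ defines a flat functional on the submodule of $M/R$ generated by $1$. Over a short interval of negative $q$ ending at $0$, extend it to a flat functional on $M/R$. As a functional on $M$, it has the form $\xi\circ q^NS^{-1}$ for a constant covector $\xi$.

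If $\sigma$ were a section of $R$, then $\xi(\mathrm{pt})=0$, so $\xi\circ N^n=0$. This would give $I=O(|\log|q||^{n-1})$ as $q\to0^-$. But $\{f\le1/|q|\}$ contains a ball whose radius is a positive multiple of $|\log|q||$. So $I$ is at least a positive multiple of $|\log|q||^n$. This is a contradiction, and Lemma 5.1 applies. ∎

### 5.2. Flag varieties

**Proposition 5.3.** *Condition (M) holds for $X=G/P$.*

*Proof.* Let $Q$ be the matrix of $c_1\star$ at $q=1$ in the Schubert basis. Cheong and Li [ChL] proved that $Q$ has non-negative entries and is irreducible in the sense of Perron–Frobenius. Put $g=q^{\deg/2}$. Then
$$g\nabla g^{-1}=q\partial_q-\tfrac12\deg+qQ .$$
It follows that the limit $R_\infty$ of the subspaces $gR(q)$, as $q\to\infty$, is $Q$-invariant.

The Taylor coefficients of $\Phi$ and $\sigma$ are determined recursively by $q\partial_q\Phi=\Phi\circ(c_1\star)$ and $q\partial_q\sigma=-c_1\star\sigma$. By induction, those of $\Phi$ are non-negative. The coefficient of $q^d$ in a degree $2j$ component of $\sigma$ is zero or has sign $(-1)^{d+j-n}$. Thus $\Phi g^{-1}$ has non-negative entries for $q>0$, and $q^{-n}g\sigma$ has non-negative entries for $q<0$.

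Suppose that $\sigma$ is a section of $R$. Normalise these two families and take subsequential limits as $q\to+\infty$ and $q\to-\infty$ respectively. We obtain a non-zero non-negative covector $\xi$ that kills $R_\infty$, and a non-zero non-negative vector $v\in R_\infty$. Then $\xi Q^dv=0$ for all $d\ge0$, contradicting irreducibility. Lemma 5.1 applies. ∎

### 5.3. Proof of Theorem A

Condition (M) is preserved by products. The quantum connection of $X_1\times X_2$ is $M_1\otimes M_2$. Choose irreducible maximal subquotients of the factors. Their tensor product has a Jordan block of size $n_1+n_2+1$. It is semisimple, by Chevalley's theorem on tensor products applied to the differential Galois group. So one of its irreducible summands contains that block.

By Theorem B and Propositions 5.2 and 5.3, it remains to recall positive mirrors for the other factors. The polynomials below are given up to an additive constant.

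* **Toric Fano manifolds.** Givental's mirror theorem [G] gives $W=\sum x^v$, summed over the primitive ray generators of the fan.

* **Complete intersections.** For degrees $d_1,\dots,d_k$ in $\mathbb{CP}^{n+k}$, put $l=n+k-\sum d_j\ge0$. The same theorem gives
$$W=\frac{\prod_j(1+x_{j,1}+\dots+x_{j,d_j-1})^{d_j}}{y_1\cdots y_l\,\prod_{j,a}x_{j,a}}+y_1+\dots+y_l .$$

* **Del Pezzo surfaces.** Only degrees $5$, $2$ and $1$ are not yet covered. Their mirrors are $(1+x)(1+y)(1+x+y)/(xy)$, $(1+x+y)^4/(xy)$ and $(1+x+y)^6/(xy^2)$; see [CCGK, P2].

* **Fano threefolds.** The 98 families with very ample anticanonical class have Minkowski polynomial mirrors [CCGK]. These have non-negative coefficients and reflexive Newton polytopes. The other seven families have explicit mirrors of Givental type, which are also positive; see [P1, Proposition 29 and the paragraph before it] and [P2].

This proves Theorem A. ∎
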